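\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Scattering for the Critical Schr\"odinger-Debye System]{Large Data Scattering for the Defocusing Critical Schr\"odinger-Debye System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every solution of the defocusing Schr\"odinger-Debye system in the critical dimension $N=2$, with data in $L^2\times L^2$, is global and scatters. No smallness, symmetry or decay is assumed, and the space-time bounds are uniform in the relaxation time $\mu$ when $\|u_0\|_{L^2}^2+\mu\|v_0\|_{L^2}^2$ is bounded. Although the energy increases along the flow, solutions with data in $H^1\times L^2$ or $H^s\times H^s$, $s>0$, stay bounded and scatter in these spaces. For this sign, this excludes the blow-up at infinity left open in \cite{COS}. As $\mu\to0$, the solutions converge to those of the cubic Schr\"odinger equation uniformly for all $t\ge0$. The proof uses a logarithmic Morawetz inequality which rules out self-accelerating waves.
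\end{abstract}

\maketitle

\section{\textbf{Introduction}}

This paper concerns the long time behavior of the Initial Value Problem (IVP)
\begin{equation}\label{SD}
\begin{cases}
iu_t+\frac12\Delta u=uv, & t\ge0,\ x\in\R^N,\\
\mu v_t+v=\lambda|u|^2, & \mu>0,\ \lambda=\pm1,\\
u(0)=u_0,\quad v(0)=v_0,
\end{cases}
\end{equation}
known as the Schr\"odinger-Debye system. The complex function $u$ is the envelope of a light wave. The real function $v$ describes the change that the wave induces in the refractive index, with relaxation time $\mu$ (see \cite{Newell}). Setting $\mu=0$ gives the cubic Nonlinear Schr\"odinger equation (\textbf{NLS})
\begin{equation}\label{NLS}
iu_t+\tfrac12\Delta u=\lambda|u|^2u.
\end{equation}
As for \eqref{NLS}, the sign $\lambda=1$ is called defocusing and the dimension $N=2$ critical.

The \emph{mass} $\int|u|^2dx$ is conserved by \eqref{SD}. The energy is not:
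\begin{equation}\label{energy}
E(t)=\int\bigl\{|\nabla u|^2+2v|u|^2-\lambda v^2\bigr\}dx,\qquad
\frac{d}{dt}E(t)=2\lambda\mu\int v_t^2\,dx.
\end{equation}
In the defocusing case $E$ \emph{increases}, so \eqref{energy} gives no bound that is uniform in time. The second equation can be integrated:
\begin{equation}\label{v}
v(t)=e^{-t/\mu}v_0+\frac\lambda\mu\int_0^te^{-(t-t')/\mu}|u(t')|^2dt'.
\end{equation}
We write $S(t)=e^{it\Delta/2}$ for the free group. Section 1.1 recalls earlier work, and Section 1.2 describes the results and the method.

\subsection{Overview of former results}

The local theory for \eqref{SD} began with Bid\'egaray \cite{Bidegaray}. It was refined for $N=1$ in \cite{CL,CM} and for $N=2,3$ in \cite{COS}. Whether the delay prevents collapse when $N=2$ was asked by Fibich and Papanicolaou \cite{FP} and studied numerically by Besse and Bid\'egaray \cite{BB}. On bounded time intervals the answer is as follows.

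\begin{theorem}[\emph{Corcho-Oliveira-Silva} \cite{COS}]
Let $N=2$, $\lambda=\pm1$ and $(u_0,v_0)\in H^1\times L^2$. Then \eqref{SD} has a unique solution in $C([0,\infty);H^1\times L^2)$.
\end{theorem}

The proof iterates Gronwall's lemma, and its authors point out that it allows blow-up at infinity. Global existence in $L^2\times L^2$ is indicated in a remark of \cite{COS}, and other spaces were treated by Carvajal and Gamboa \cite{CG}. To our knowledge, the asymptotic behavior was known only for small, localized data. Put $\Sigma=\{f\in H^1:\ xf\in L^2\}$.

\begin{theorem}[\emph{Correia-Oliveira} \cite{CO}]\label{t.CO}
Let $N=2$ and let $(u_0,v_0)\in\Sigma\times H^1$ be sufficiently small. Then, as $t\to\infty$, $S(-t)u(t)$ converges in $\Sigma$, $v(t)\to0$ in $H^1$, and $\|u(t)\|_{L^p}=O(t^{-1+2/p})$ for $2<p<\infty$.
\end{theorem}

The limit $\mu\to0$ was studied for $N=1$ in \cite{CC}, and for $N=4$, $\lambda=-1$ in \cite{CS}. For the limit equation itself, the large data problem was solved by Dodson, after the radial case had been settled in \cite{KTV}.

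\begin{theorem}[\emph{Dodson} \cite{Dodson}]\label{t.Dodson}
Let $N=2$ and $\lambda=1$. For every $u_0\in L^2$, the solution of \eqref{NLS} is global and belongs to $L^4(\R\times\R^2)$.
\end{theorem}

\subsection{Main results in dimension $\boldsymbol{N=2}$}

From now on $N=2$ and $\lambda=1$. We prove that all solutions with data in $L^2\times L^2$ satisfy
\[
\int_0^\infty\!\!\int_{\R^2}\bigl(|u|^4+v^2\bigr)dx\,dt\le C\bigl(\|u_0\|_{L^2}^2+\mu\|v_0\|_{L^2}^2\bigr),
\]
where $C(\cdot)$ is a finite function independent of $\mu$, and that they scatter (Theorem \ref{t.main}). It follows that the medium transfers only a finite amount of energy to the wave, that there is no blow-up at infinity, and that Theorem \ref{t.CO} holds for data of any size (Theorem \ref{t.reg}). It also follows that \eqref{NLS} approximates \eqref{SD} on the whole half-line $t\ge0$ (Theorem \ref{t.limit}).

Theorem \ref{t.Dodson} is used in the proof, but it only describes waves that are wide and slow compared with the delay. The system has neither scaling nor Galilean invariance, and the delay adds terms without a sign to the usual Morawetz identities. Three further behaviors have to be excluded.

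\begin{enumerate}
\item[(1)] \emph{Concentration.} A narrow wave sees an almost static, nonnegative potential whose $L^1$ norm is bounded by the mass. Such a potential has no bound states, and the wave leaves before it can reinforce it. This bounds $\|v(t)\|_{L^2}$ for all times.
\item[(2)] \emph{Recurrence at the scale of the delay.} A bounded substitute for $E$, built from a resolvent, shows that a recurrent solution would have a stationary limit.
\item[(3)] \emph{Self-acceleration.} A fast wave leaves a repulsive wake, which pushes it forward. A localized wave could conceivably gain speed in this way forever.
\end{enumerate}

For (3) we weight the momentum density by $1/\Theta$, where $\Theta$ is the mass behind the point plus a small constant $\eta$. The growth rate of this weighted momentum has an upper bound \emph{independent of $\eta$} (Lemma \ref{l.mor}). For a wave accelerating as a whole, that rate would be of order $\log(1/\eta)$.

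The reduction to a minimal counterexample follows Kenig and Merle \cite{KM}, Keraani \cite{Keraani}, and Tao, Visan and Zhang \cite{TVZ}. Weights that are linear in the cumulative mass give the interaction Morawetz inequalities of \cite{CGT,PV}. A different nonlinear multiplier, also built from the cumulative mass, was recently used by Yang \cite{Yang} to prove blow-up for the focusing NLS. The picture behind (3) is familiar in optics, where pulses accelerated by the Raman effect leave a tail behind them (see \cite{GB}).

\section{\textbf{Space-time bounds and scattering in $\boldsymbol{L^2\times L^2}$}}

We denote by $\|\cdot\|_p$ the norm of $L^p(\R^2)$ and put $H_0=-\frac12\Delta$. For an interval $I$, let
\[
L^p_I=L^p(I\times\R^2),\qquad X_I=C_b(I;L^2)\cap L^4_I.
\]
All potentials are real. A solution of \eqref{SD} is a pair $(u,v)$ that lies in $X_J\times C(J;L^2)$ for every compact interval $J$ of its lifespan and satisfies the equations in integral form. This includes all solutions that are continuous with values in $H^1\times L^2$.

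\begin{theorem}\label{t.main}
Let $N=2$ and $\lambda=1$. For every $M>0$ there is $C(M)<\infty$ with the following property. If $\mu>0$ and
\begin{equation}\label{data}
\|u_0\|_2^2+\mu\|v_0\|_2^2\le M,
\end{equation}
then \eqref{SD} has a unique solution on $[0,\infty)$, and
\begin{enumerate}
\item[(i)] $\|u\|_{L^4_{[0,\infty)}}+\|v\|_{L^2_{[0,\infty)}}+\mu^{1/2}\sup_{t\ge0}\|v(t)\|_2\le C(M)$;
\smallskip
\item[(ii)] there is $u_+\in L^2$ such that $\|u(t)-S(t)u_+\|_2+\|v(t)\|_2\to0$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Preliminary Estimates}

For $V\in L^2_\R$, $\tau\in[-\infty,\infty]$, $f\in L^2$ and $F\in L^{4/3}_\R$, consider the linear equation
\begin{equation}\label{lin}
u(t)=S(t)f-i\int_\tau^tS(t-t')(Vu+F)(t')\,dt'.
\end{equation}
When $F=0$ its solution is denoted by $\cU(V,\tau,f)$.

\begin{lemma}\label{l.lin}
If $\|V\|_{L^2_\R}\le A$, then \eqref{lin} has a unique solution $u\in X_\R$, and
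\[
\|u\|_{X_\R}\le C_A\bigl(\|f\|_2+\|F\|_{L^{4/3}_\R}\bigr),\qquad
\|u\|_{L^4_\R}\le C_A\bigl(\|S(\cdot)f\|_{L^4_\R}+\|F\|_{L^{4/3}_\R}\bigr).
\]
The function $S(-t)u(t)$ is continuous on $[-\infty,\infty]$. For any $\tilde u=\cU(V,\tilde\tau,\tilde f)$ one has $\frac d{dt}\lan u,\tilde u\ran=-i\lan F,\tilde u\ran$. If $F=0$, the mass is conserved and
\begin{equation}\label{poly}
\|u\|_{L^4_\R}^4\le C(1+A^2)\|f\|_2^4.
\end{equation}
\end{lemma}

\begin{proof}
Starting from $\tau$, divide $\R$ into $O(1+A^2)$ intervals on which $V$ is small in $L^2$. Since $\|Vu\|_{L^{4/3}}\le\|V\|_{L^2}\|u\|_{L^4}$, the Strichartz estimates give existence, uniqueness, continuity and the first bound. The second bound is the first one applied to $u-S(\cdot)f$. The identity follows by mollifying in $x$. Finally, \eqref{poly} follows by summing over the intervals and using the conservation of mass.
\end{proof}

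\begin{lemma}\label{l.weak}
Let $V_n\wto V$ in $L^2_\R$, $\tau_n\to\tau$ in $[-\infty,\infty]$ and $f_n\wto f$ in $L^2$. Then $u_n=\cU(V_n,\tau_n,f_n)$ converges to $u=\cU(V,\tau,f)$ in $L^2_{loc}(\R^3)$. If $f_n\to f$ strongly, then $u_n\to u$ in $X_\R$.
\end{lemma}

\begin{proof}
Let $F_n\wto0$ in $L^2_\R$ be supported in a fixed compact set $K$, and let $\sigma_n\in[-\infty,\infty]$. We claim that the solution $z_n$ of \eqref{lin} with data $(V_n,\sigma_n,0,F_n)$ tends to $0$ in $X_\R$.

By Lemma \ref{l.lin} it suffices to prove this for $D_n(t)=\int_{\sigma_n}^tS(t-t')F_n\,dt'$. The local smoothing estimate (see \cite{KPV}) gives $\|S(\cdot)h\|_{L^2(K)}\le C_KR^{-1/2}\|h\|_2$ when $\widehat h$ is supported in $|\xi|\ge R$. By duality, these frequencies contribute $O(R^{-1/2})$ to $\|D_n(t)\|_2$, uniformly in $n$ and $t$. On $|\xi|\le R$, the functions $\int_{-\infty}^te^{it'|\xi|^2/2}\widehat{F_n}(t',\xi)dt'$ are equicontinuous, constant in $t$ for large $|t|$, and tend to $0$ pointwise, hence uniformly. Thus $D_n\to0$ in $L^\infty_tL^2_x$. Interpolating with the Strichartz bound in $L^3_tL^6_x$ proves the claim.

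Suppose that $f_n\to f$. The difference $u_n-u$ solves \eqref{lin} with data
\[
\bigl(V_n,\ \tau_n,\ f_n-S(-\tau_n)u(\tau_n),\ (V_n-V)u\bigr).
\]
The third entry tends to $0$. In the fourth, approximate $u$ in $L^4_\R$ by a test function and use the claim. This gives $u_n\to u$ in $X_\R$.

Now suppose only that $f_n\wto f$. For $t\in\R$ and $h\in L^2$, the solutions $y_n=\cU(V_n,t,S(-t)h)$ converge in $X_\R$, and $\lan u_n(t),h\ran=\lan f_n,S(-\tau_n)y_n(\tau_n)\ran$. Hence $u_n(t)\wto u(t)$, and so $F_n=\mathbf 1_K(u_n-u)\wto0$. Apply the claim with $\sigma_n=-\infty$. By the identity in Lemma \ref{l.lin},
\[
\Bigl|\int\lan F_n,u_n\ran dt\Bigr|\le\|z_n\|_{X_\R}\|f_n\|_2\to0.
\]
Since also $\int\lan F_n,u\ran dt\to0$, we get $\|F_n\|_{L^2_\R}\to0$.
\end{proof}

If $V\in L^2(\R^2)$ does not depend on time, then $H=H_0+V$ is self-adjoint on $H^2$. On bounded intervals $e^{-itH}f$ is the solution given by Lemma \ref{l.lin}, as one sees by first taking $f\in H^2$. We shall use the theorem of Koch and Tataru \cite{KT}: \emph{if $V\in L^{3/2}(\R^2)$, then $H_0+V$ has no positive eigenvalue.} It yields a uniform version of the RAGE theorem.

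\begin{lemma}\label{l.rage}
For all $A,\varepsilon>0$ there is $T\ge1$ such that, whenever $V\ge0$, $\|V\|_1\le A$, $\|V\|_2\le A$ and $f\in L^2$,
\[
\frac1T\int_0^T\!\!\int V|e^{-itH}f|^2dx\,dt\le\varepsilon\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
We first show that, for each $\delta>0$,
\begin{equation}\label{quasi}
\|\psi\|_4\le\delta\|\psi\|_2+C_{A,\delta}\|(H-\omega)\psi\|_2\qquad(\psi\in H^2,\ \omega\in\R).
\end{equation}
Otherwise there are $V_n,\omega_n,\psi_n$ with $\|\psi_n\|_4=1$, $\|\psi_n\|_2\le1/\delta$ and $e_n=(H_0+V_n-\omega_n)\psi_n\to0$ in $L^2$.

Assume that $|\omega_n|\to\infty$ and let $\cR_n=(H_0-\omega_n-i)^{-1}$. Its convolution kernel is a Hankel function, bounded by $C\min\{|k_nx|^{-1/4},|k_nx|^{-1/2}\}$ with $k_n=|\omega_n+i|^{1/2}$. The kernel therefore tends to $0$ in $L^5$, and $\|\cR_n\|_{10/9\to10}\to0$. Interpolating with $\|\cR_n\|_{2\to2}\le1$ gives $\|\cR_n\|_{4/3\to4}\to0$. As $2i\cR_n\cR_n^*=\cR_n-\cR_n^*$, also $\|\cR_n\|_{2\to4}\to0$. Then $\psi_n=\cR_n(e_n-i\psi_n-V_n\psi_n)$ tends to $0$ in $L^4$, a contradiction.

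So we may assume $\omega_n\to\omega$. Since $\|V_n\psi_n\|_2\le CA\|\psi_n\|_2^{1/2}\|\Delta\psi_n\|_2^{1/2}$, the sequence $\psi_n$ is bounded in $H^2$. Moreover $\|\psi_n\|_\infty\ge\delta$. After translations and extraction, $\psi_n\to\psi\ne0$ locally uniformly and weakly in $H^2$, and $V_n\wto V$ in $L^2$, with $0\le V\in L^1\cap L^2$. Thus $(H_0+V)\psi=\omega\psi$. Pairing with $\psi$ shows that $\omega>0$, which contradicts \cite{KT}. This proves \eqref{quasi}.

Take $f\in H^2$ and $\chi\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$. Apply \eqref{quasi} to
\[
\psi_\omega=\int\chi(t/T)e^{it(\omega-H)}f\,dt,\qquad\text{for which}\quad
(H-\omega)\psi_\omega=-\frac iT\int\chi'(t/T)e^{it(\omega-H)}f\,dt.
\]
Use $\int V|\psi_\omega|^2\le A\|\psi_\omega\|_4^2$ and integrate in $\omega$. By Plancherel's theorem, the average in the statement is at most $CA(\delta^2+C_{A,\delta}^2T^{-2})\|f\|_2^2$. Choose $\delta$ and then $T$.
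\end{proof}

The next lemma replaces \eqref{energy} for solutions that are only in $L^2$.

\begin{lemma}\label{l.energy}
Let $J$ be a compact interval, $v\in C(J;L^2)$, $v_t\in L^2_J$ and $\sup_J\|v(t)\|_2\le A$. Let $u\in X_J$ solve $iu_t=H(t)u$, where $H(t)=H_0+v(t)$. For $\kappa\ge\kappa_0(A)$ put
\[
u_\kappa=\kappa(H(t)+\kappa)^{-1}u,\qquad Q_\kappa(t)=\bigl\lan\kappa H(t)(H(t)+\kappa)^{-1}u,u\bigr\ran.
\]
Then $|Q_\kappa|\le3\kappa\|u\|_2^2$ and, for almost every $t$,
\begin{equation}\label{ukappa}
\|u_\kappa\|_4\le2\|u\|_4,\qquad\|u_\kappa-\kappa(H_0+\kappa)^{-1}u\|_4\le CA\kappa^{-1/2}\|u\|_4.
\end{equation}
Moreover, for $t_1,t_2\in J$,
\begin{equation}\label{Q}
Q_\kappa(t_2)-Q_\kappa(t_1)=\int_{t_1}^{t_2}\!\!\int v_t|u_\kappa|^2dx\,dt.
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $\cR_0=(H_0+\kappa)^{-1}$ has $L^1$ norm $1/\kappa$ and $L^2$ norm $C\kappa^{-1/2}$. Hence $\|v\cR_0\|_{2\to2}+\|\cR_0v\|_{4\to4}\le CA\kappa^{-1/2}\le\frac12$ for large $\kappa$. Then $\cR(t)=(H(t)+\kappa)^{-1}$ exists, and the bounds follow from $\cR=\cR_0-\cR_0v\cR$ and $Q_\kappa=\kappa\|u\|_2^2-\kappa^2\lan\cR u,u\ran$.

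The operators $\cR(t)$ are uniformly bounded from $L^2$ to $H^2$. As operators on $L^2$ they are absolutely continuous in $t$, with derivative $-\cR v_t\cR$. Also $u\in C^1(J;H^{-2})$. With $u^h=u(t+h)$, the increment of $\lan\cR u,u\ran$ between $t$ and $t+h$ is
\[
\lan(\cR(t+h)-\cR(t))u^h,u^h\ran+\re\lan\cR(t)(u^h+u),u^h-u\ran.
\]
So $Q_\kappa$ is absolutely continuous. The last term, divided by $h$, tends to $2\re\lan\cR u,-iHu\ran=0$, and the first term gives \eqref{Q}.
\end{proof}

We also need an anisotropic Strichartz estimate. For $k\in\mathbb Z$ let
\[
n_k(f)=\operatorname*{ess\,sup}_{x_2}\|f(\cdot,x_2)\|_{L^2(k,k+1)},\qquad
\|f\|_Y=\Bigl(\sum_kn_k(f)^4\Bigr)^{1/4}.
\]

\begin{lemma}\label{l.Y}
If $iu_t+\frac12\Delta u=F$ on $J$ and $t_0\in J$, then $\|u\|_{L^4(J;Y)}\le C(\|u(t_0)\|_2+\|F\|_{L^{4/3}_J})$.
\end{lemma}

\begin{proof}
Let $\mathcal B=L^1_{x_2}(\R;L^2(0,1))$. Identify a function with the sequence of its restrictions to the strips $k<x_1<k+1$, so that $Y=\ell^4(\mathcal B')$. If $S_1$ is the free group in the variable $x_1$, then
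\[
|S(t)f(x)|\le C|t|^{-1/2}\int\bigl|S_1(t)f(\cdot,y_2)\bigr|(x_1)\,dy_2.
\]
The integral does not depend on $x_2$, and its $L^2_{x_1}$ norm is at most $\|f\|_{\ell^1(\mathcal B)}$. Thus $S(t):\ell^1(\mathcal B)\to\ell^2(\mathcal B')$ has norm at most $C|t|^{-1/2}$. By duality the same holds from $\ell^2(\mathcal B)$ to $\ell^\infty(\mathcal B')$, and by interpolation from $\ell^{4/3}(\mathcal B)$ to $Y$. The $TT^*$ argument and the Hardy-Littlewood-Sobolev inequality give $\|S(\cdot)f\|_{L^4(\R;Y)}\le C\|f\|_2$. The term $F$ is handled by the dual Strichartz estimate and the Christ-Kiselev lemma \cite{CK}, which applies because $4/3<4$.
\end{proof}

\subsection{A Logarithmic Morawetz Inequality}

Given $w(t,x)$ and $\eta>0$, define the functions of $(t,x_1)$
\[
\rho=\int|w|^2dx_2,\qquad j=\im\int\overline w\,\partial_1w\,dx_2,\qquad\Theta=\eta+\int_{-\infty}^{x_1}\rho,
\]
and the functionals
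\[
\cP(t)=\int j\,dx_1,\qquad\cM(t)=\int\frac j\Theta\,dx_1.
\]

\begin{lemma}\label{l.mor}
Let $iw_t+\frac12\Delta w=vw+e$ on $J=[t_1,t_2]$. Assume that $\partial_1^kw\in X_J$ for all $k\ge0$, that $v,\partial_1v\in L^2_J$ and that $e,\partial_1e\in L^{4/3}_J$. Put
\[
\nu(t,x_1)=\|v(t,x_1,\cdot)\|_{L^\infty(\R)},\qquad\mathcal E=\|e\|_{L^{4/3}_J}\|\partial_1w\|_{X_J}.
\]
Then
\begin{gather}
\Bigl|\cP(t_2)-\cP(t_1)+\int_J\!\int|w|^2\partial_1v\,dx\,dt\Bigr|\le2\mathcal E,\label{P}\\
\cM(t_2)-\cM(t_1)\le\frac32\int_J\!\int\nu^2dx_1dt+C\bigl(\eta^{-1}+\eta^{-2}\|w\|_{X_J}^2\bigr)\mathcal E.\label{M}
\end{gather}
\end{lemma}

\begin{proof}
Primes denote $x_1$-derivatives. With $F=vw+e$, the local balance laws of mass and momentum, integrated in $x_2$, are
\[
\rho_t+j'=q_0,\qquad j_t+\sigma'=q_1,
\]
where
\[
\sigma=\int|\partial_1w|^2dx_2-\frac{\rho''}4,\quad
q_0=2\im\int\overline wF\,dx_2,\quad
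q_1=\re\int(\overline F\partial_1w-\overline w\,\partial_1F)\,dx_2.
\]
The term $vw$ contributes $-\int|w|^2\partial_1v\,dx_2$ to $q_1$, and \eqref{P} follows.

Next, $\Theta'=\rho$ and $\Theta_t=-j+q$ with $q=\int_{-\infty}^{x_1}q_0$. Therefore
\[
\frac{d\cM}{dt}=\int\Bigl(\frac{q_1}\Theta-\frac{jq}{\Theta^2}-\frac{\rho\sigma-j^2}{\Theta^2}\Bigr)dx_1.
\]
Put
\[
D=\rho\int|\partial_1w|^2dx_2-j^2-\frac{(\rho')^2}4,\qquad h=\frac\rho\Theta=(\log\Theta)'.
\]
Then $D\ge0$ by the Cauchy-Schwarz inequality, and $\rho\sigma-j^2=D+\frac14((\rho')^2-\rho\rho'')$. From $\int(h^3)'=0$ we get $\int\rho^2\rho'/\Theta^3=\int\rho^4/\Theta^4$. Integrating by parts,
\[
\int\frac{(\rho')^2-\rho\rho''}{\Theta^2}
=2\int\Bigl(\frac{(\rho')^2}{\Theta^2}-\frac{\rho^2\rho'}{\Theta^3}\Bigr)
=2\int\Bigl(\frac{\rho'}\Theta-\frac{\rho^2}{\Theta^2}\Bigr)^2=2\int(h')^2.
\]
Consequently
\begin{equation}\label{Mid}
\frac{d\cM}{dt}+\int\Bigl(\frac D{\Theta^2}+\frac12(h')^2\Bigr)dx_1=\int\Bigl(\frac{q_1}\Theta-\frac{jq}{\Theta^2}\Bigr)dx_1.
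\end{equation}
To justify these computations, mollify $w$ and $F$ in $x$. The time-integrated identities contain no $x_2$-derivatives. They pass to the limit because $\partial_1^kw\in X_J$ and $F,\partial_1F\in L^{4/3}_J$.

The potential contributes $\int v\,\partial_1(|w|^2/\Theta)\,dx$ to the right side of \eqref{Mid}. The integrand vanishes where $\rho=0$. Where $\rho>0$, decompose orthogonally in $L^2(dx_2)$:
\[
\partial_1w=\frac{\rho'/2+ij}\rho\,w+w^\perp,\qquad\rho\int|w^\perp|^2dx_2=D.
\]
This gives
\[
\partial_1\frac{|w|^2}\Theta=\frac{|w|^2}\rho\,h'+\frac{2\re(\overline ww^\perp)}\Theta.
\]
The contribution of the potential is thus at most
\[
\int\nu\Bigl(|h'|+\frac{2\sqrt D}\Theta\Bigr)dx_1\le\int\Bigl(\frac12(h')^2+\frac D{\Theta^2}+\frac32\nu^2\Bigr)dx_1,
\]
and the first two terms are absorbed by the left side of \eqref{Mid}. The remaining terms are
\[
2\re\int\frac{\overline e\,\partial_1w}\Theta\,dx-\re\int\frac{\overline we\rho}{\Theta^2}\,dx-\int\frac{jq}{\Theta^2}\,dx_1.
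\]
Since $\|\rho\|_{L^\infty}+\|j\|_{L^1}\le3\|w\|_2\|\partial_1w\|_2$ and $|q|\le2\|w\|_4\|e\|_{4/3}$, they give the last term of \eqref{M}.
\end{proof}

\subsection{Reduction to Compact Solutions}

Local existence for \eqref{SD} is standard (see \cite{Bidegaray}). Indeed, \eqref{v} gives
\[
\|v\|_{L^2_{[0,T]}}\le T^{1/2}\|v_0\|_2+\mu^{-1}T\|u\|_{L^4_{[0,T]}}^2,
\]
so a contraction in $X_{[0,T]}$ yields a unique solution, with $T=T(\mu,\|u_0\|_2,\|v_0\|_2)$. It can be continued as long as $\|v(t)\|_2$ stays bounded.

\begin{proposition}\label{p.v}
For every $M>0$ there is $B=B(M)$ such that, under \eqref{data}, the solution is global and $\mu\|v(t)\|_2^2\le B$ for all $t\ge0$.
\end{proposition}

To recover the symmetries of \eqref{NLS}, we embed \eqref{SD} in the family
\begin{equation}\label{family}
iu_t+\tfrac12\Delta u=uv,\qquad av_t+b\cdot\nabla v+v=|u|^2,\qquad p=(a,b)\in[0,\infty)\times\R^2.
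\end{equation}
For $g=(\theta,r,\xi,y,s)\in(\R/2\pi\mathbb Z)\times(0,\infty)\times\R^2\times\R^2\times\R$, define
\begin{equation}\label{sym}
\begin{split}
(gu)(t,x)&=re^{i(\theta-r\xi\cdot x-r^2|\xi|^2t/2)}\,u(s+r^2t,\ y+rx+r^2t\xi),\\
(gv)(t,x)&=r^2v(s+r^2t,\ y+rx+r^2t\xi),\qquad gp=\Bigl(\frac a{r^2},\frac{b-a\xi}r\Bigr).
\end{split}
\end{equation}
These maps form a group $G$ and take solutions $(u,v,p)$ of \eqref{family} to solutions. They preserve the mass, the space-time norms $\|u\|_{L^4}$ and $\|v\|_{L^2}$, and $\sup_ta\|v(t)\|_2^2$. The subgroup $G_0=\{s=0\}$ acts unitarily on the data $u(0)$.

Fix $B>0$. Let $\cS$ be the class of solutions $(u,v,p)$ of \eqref{family}, each defined on some open interval $I$, such that $(u,v)\in X_J\times L^2_J$ for all compact $J\subset I$ and
\begin{equation}\label{aB}
a\|v(t)\|_2^2\le B\quad\text{for almost every }t\in I.
\end{equation}
The second equation is understood in the sense of distributions. In this class,
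\begin{equation}\label{vu}
\|v\|_{L^2_J}^2\le B+\|u\|_{L^4_J}^4.
\end{equation}
For $a=0$ this follows from Plancherel's theorem. For $a>0$ we reduce to $b=0$ by \eqref{sym} and integrate $a\frac d{dt}\|v\|_2^2+\|v\|_2^2\le\|u\|_4^4$. Define
\[
\cZ(m)=\sup\bigl\{\|u\|_{L^4_I}^4:\ (u,v,p)\in\cS,\ \|u\|_2^2\le m\bigr\},\qquad m_*=\sup\{m:\ \cZ(m)<\infty\}.
\]
By \eqref{poly} and \eqref{vu},
\begin{equation}\label{small}
\cZ(m)\le C(1+B)m^2\quad\text{for small }m,
\end{equation}
so $m_*>0$. Our goal is to show that $m_*=\infty$.

We say that $(u_n,v_n,p_n)$, defined on $I_n$, \emph{converges} to $(u,v,p)$, defined on $I$, if $p_n\to p$ and if every compact $J\subset I$ lies in $I_n$ for large $n$, with $u_n\to u$ in $X_J$ and $v_n\wto v$ in $L^2_J$.

\begin{proposition}\label{p.compact}
Suppose that $m_*<\infty$. Then there are a solution $(u,v,p)\in\cS$ on $\R$, of mass $m_*$, and symmetries $T_t=(0,1,\xi(t),y(t),t)$, $t\in\R$, with the following property. Every sequence $T_{t_n}(u,v,p)$ has a subsequence converging to an element of $\cS$ that is defined on $\R$ and has mass $m_*$. Moreover, one of the following holds:
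\begin{enumerate}
\item[(A)] $a>0$, $b=0$ and $\xi(t)\equiv0$;
\item[(B)] $a=0$ and $b\ne0$.
\end{enumerate}
\end{proposition}

In particular, such a solution satisfies
\begin{equation}\label{precomp}
\{T_ku:\ k\in\mathbb Z\}\ \text{ is precompact in }X_{[0,1]}.
\end{equation}

\begin{proposition}\label{p.rigid}
Neither {\rm(A)} nor {\rm(B)} can occur. Hence $\cZ(m)<\infty$ for all $m$ and $B$.
\end{proposition}

\subsection{Proof of Proposition \ref{p.v}}

Let $T$ be given by Lemma \ref{l.rage} with $A=\max\{M,2\}$ and $\varepsilon=1/(2M)$. Let $B>M$, and suppose that $\mu\|v(t)\|_2^2$ reaches the value $B$ for the first time at $t_0$. Below, $o(1)$ denotes a quantity that tends to $0$ as $B\to\infty$, at a rate depending only on $M$.

By scaling we may assume that $\mu=B$. Then
\[
\|v(t)\|_2\le\|v(t_0)\|_2=1\quad(0\le t\le t_0),\qquad\|v_0\|_2^2\le M/B.
\]
Let $J=[t_1,t_0]$, where $t_1=\max\{0,t_0-T\}$. By \eqref{poly}, $\|u\|_{L^4_J}$ is bounded in terms of $M$. The equation $Bv_t=|u|^2-v$ then gives $\sup_J\|v(t)-v(t_0)\|_2=o(1)$. For large $B$ this forces $t_1>0$, so $|J|=T$.

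By \eqref{v}, the function $V=v(t_0)-e^{-t_0/B}v_0$ satisfies
\[
V\ge0,\qquad\|V\|_1\le M,\qquad\|V\|_2\le2,\qquad\|v-V\|_{L^2_J}=o(1).
\]
Lemma \ref{l.lin} shows that $u(t)-e^{-i(t-t_1)(H_0+V)}u(t_1)=o(1)$ in $L^4_J$. By the choice of $T$,
\[
0\le\frac B2\bigl(\|v(t_0)\|_2^2-\|v(t_1)\|_2^2\bigr)=\int_J\!\int(v|u|^2-v^2)\,dx\,dt\le\frac T2-T+o(1).
\]
This is impossible if $B=B(M)$ is large. \qed

\subsection{Proof of Proposition \ref{p.compact}}

We use the profile decomposition of Merle and Vega \cite{MV} (see also \cite{KV,TVZ}), in the following form. If $f_n$ is bounded in $L^2$, then along a subsequence there are $\phi^k\in L^2$, possibly zero, and $g_n^k\in G$, $k\ge1$, such that:
\begin{enumerate}
\item[(a)] $\bigl(g_n^kS(\cdot)f_n\bigr)(0)\wto\phi^k$, and $\sum_k\|\phi^k\|_2^2\le\limsup_n\|f_n\|_2^2$;
\item[(b)] $\lim_{K\to\infty}\limsup_n\bigl\|S(\cdot)f_n-\sum_{k\le K}(g_n^k)^{-1}S(\cdot)\phi^k\bigr\|_{L^4_\R}=0$;
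\item[(c)] the sequences $g_n^k$ are asymptotically orthogonal, so that for $k\ne l$ and $w,\tilde w\in L^4_\R$ the product of $(g_n^k)^{-1}w$ and $(g_n^l)^{-1}\tilde w$ tends to $0$ in $L^2_\R$.
\end{enumerate}
Call an element of $\cS$ \emph{critical} if it has mass $m_*$ and $u$ has infinite $L^4$ norm near both ends of its interval.

\begin{lemma}\label{l.PS}
Let $(u_n,v_n,p_n)\in\cS$ be defined on $I_n\ni0$, with $\limsup\|u_n\|_2^2\le m_*<\infty$. Assume that the $L^4$ norms of $u_n$ on $I_n\cap\{t>0\}$ and on $I_n\cap\{t<0\}$, which may be infinite, both tend to infinity. Then there are $g_n\in G_0$ such that a subsequence of $g_n(u_n,v_n,p_n)$ converges to a critical solution whose interval contains $0$.
\end{lemma}

\begin{proof}
For $L\in\mathbb N$ and large $n$, choose a compact interval $W_n^L\subset I_n$ around $0$ such that $\iint|u_n|^4=L$ on each of its two sides. Put $V_n^L=\mathbf 1_{W_n^L}v_n$ and $u_n^L=\cU(V_n^L,0,u_n(0))$. Then $u_n^L=u_n$ on $W_n^L$, and $\|V_n^L\|_{L^2_\R}^2\le B+2L$ by \eqref{vu}.

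Apply the profile decomposition to $u_n(0)$ and put $m_k=\|\phi^k\|_2^2$. In the time variable of $g_n^ku_n$, the time $0$ becomes some $\tau_n^k$ and $W_n^L$ becomes an interval $W_n^{k,L}$. By a diagonal argument we may assume, for all $k$ and $L$, that:
\begin{itemize}
\item $g_n^kV_n^L\wto V^{k,L}$ in $L^2_\R$, and $\tau_n^k\to\tau^k\in[-\infty,\infty]$;
\item the endpoints of $W_n^{k,L}$ converge in $[-\infty,\infty]$ to those of an open, possibly empty, interval $W^{k,L}$;
\item either $g_n^kp_n\to p^k$, or $|g_n^kp_n|\to\infty$.
\end{itemize}
Note that $V^{k,L}=0$ outside $W^{k,L}$. Put $u^{k,L}=\cU(V^{k,L},\tau^k,\phi^k)$. By (a) and Lemma \ref{l.weak}, $g_n^ku_n^L\to u^{k,L}$ in $L^2_{loc}(\R^3)$.

If $g_n^kp_n\to p^k$, we can pass to the limit in \eqref{family} and \eqref{aB}, and $(u^{k,L},V^{k,L},p^k)\in\cS$ on $W^{k,L}$. If instead $g_n^kp_n=(a_n,b_n)$ diverges, then $V^{k,L}=0$. This follows from \eqref{aB} when $a_n$ is unbounded. When $a_n$ is bounded, dividing the second equation by $|b_n|$ shows that a spatial directional derivative of the $L^2$ function $V^{k,L}$ vanishes. In all cases,
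\begin{equation}\label{each}
\|u^{k,L}\|_{L^4_{W^{k,L}}}^4\le\cZ(m_k)+Cm_k^2.
\end{equation}

Now use the linearity of $\cU(V_n^L,0,\cdot)$. By the strong part of Lemma \ref{l.weak}, the $k$-th profile contributes $(g_n^k)^{-1}u^{k,L}+o(1)$ to $u_n^L$ in $L^4_\R$. By (b) and the second bound of Lemma \ref{l.lin}, the contribution of the remainder is negligible for fixed $L$. By (c), the cross terms in $\iint|u_n^L|^4$ vanish in the limit. Hence \eqref{each} gives
\[
2L\le\sum_k\bigl(\cZ(m_k)+Cm_k^2\bigr)\qquad\text{for every }L.
\]
If all $m_k$ were smaller than $m_*$, this series would converge, by \eqref{small} and $\sum m_k\le m_*$. Therefore $m_k=m_*$ for some $k$.

For this $k$ the convergence in (a) is strong, so $g_n^ku_n^L\to u^{k,L}$ in $X_\R$. It follows that $\iint|u^{k,L}|^4=L$ on each side of $\tau^k$ in $W^{k,L}$. In particular $\tau^k$ is finite and belongs to $W^{k,L}$. Also $g_n^kp_n$ converges, since otherwise $2L\le Cm_*^2$ for all $L$. The intervals $W^{k,L}$ increase with $L$, and on each of them $(u^{k,L},V^{k,L})$ is the limit of the same sequence $g_n^k(u_n,v_n)$. These limits define a critical solution on the union of the intervals. Composing $g_n^k$ with the time translation by $\tau_n^k$ gives the required $g_n\in G_0$.
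\end{proof}

By the definition of $m_*$, there are solutions with mass at most $m_*+1/n$ and $L^4$ norm at least $n$. After time translations Lemma \ref{l.PS} applies to them, so critical solutions exist.

Let $\psi(x)=e^{-|x|^2}$ and $[f]=\sup_{g\in G_0}|\lan gf,\psi\ran|$. This is a continuous, $G_0$-invariant norm on $L^2$. Let $\cK$ be the set of critical solutions with $0\in I$ and $|\lan u(0),\psi\ran|\ge\frac12[u(0)]$.

The set $\cK$ is sequentially compact. Indeed, take a sequence in $\cK$, and let $g_n$ and the limit $u$ be given by Lemma \ref{l.PS}. Then $\liminf|\lan g_n^{-1}u(0),\psi\ran|\ge\frac12[u(0)]>0$. Elements of $G_0$ that leave every compact set tend weakly to $0$ as operators. So $g_n$ has a convergent subsequence, along which the original sequence converges in $\cK$.

Compactness gives $\delta>0$ such that all elements of $\cK$ are defined on $[-\delta,\delta]$. It also shows that their parameters $p$ form a compact set. This set does not contain $0$: for $p=0$ the system is \eqref{NLS}, and Theorem \ref{t.Dodson} applies. Thus, for some $c>0$,
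\begin{equation}\label{pc}
c\le|p|\le1/c\quad\text{on }\cK.
\end{equation}
For any critical solution and any $t\in I$, we can choose $g_t=(\theta(t),r(t),\xi(t),y(t),t)$ such that $g_t(u,v,p)\in\cK$.

\smallskip
\noindent\textbf{Case 1: $\boldsymbol{a>0}$ throughout $\boldsymbol\cK$.} Then $a$ is bounded below on $\cK$. Take any critical solution and make $b=0$ by a Galilean transformation. By \eqref{sym} and \eqref{pc}, the functions $r(t)$, $1/r(t)$ and $\xi(t)$ are bounded.

\smallskip
\noindent\textbf{Case 2: $\boldsymbol{a=0}$ for some element of $\boldsymbol\cK$.} Take any critical solution with $a=0$. By \eqref{sym} and \eqref{pc}, $b\ne0$, and $r(t)$ and $1/r(t)$ are bounded.

\smallskip
In both cases $I$ contains $[t-\delta r(t)^2,t+\delta r(t)^2]$ for each $t\in I$, so $I=\R$. Define $T_t$ from $g_t$ by setting $\theta=0$, $r=1$ and, in Case 1, $\xi=0$. Then $g_tT_t^{-1}$ stays in a compact subset of $G_0$. Hence every sequence $T_{t_n}(u,v,p)$ has a subsequence converging to a critical solution with the same $p$. By what we have just proved, the limit is defined on $\R$. \qed

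\subsection{Proof of Proposition \ref{p.rigid}}

Write $J_k=[k,k+1]$.

\smallskip
\noindent\textbf{Case (A).} Here $av_t=|u|^2-v$ and $\|v(t)\|_2^2\le B/a$. So $\|v_t\|_{L^2_{J_k}}$ is bounded in $k$, and Lemma \ref{l.energy} applies. The operators $\kappa(H_0+\kappa)^{-1}$ form an approximate identity and commute with translations. By \eqref{precomp} and \eqref{ukappa},
\[
\varepsilon(\kappa):=\sup_k\|u_\kappa-u\|_{L^4_{J_k}}\to0\qquad(\kappa\to\infty).
\]
For $K\in\mathbb N$, identity \eqref{Q} gives
\[
a\int_0^K\|v_t\|_2^2\,dt=\Bigl[Q_\kappa-\tfrac12\|v\|_2^2\Bigr]_0^K+\int_0^K\!\!\int v_t\bigl(|u|^2-|u_\kappa|^2\bigr)dx\,dt\le C_\kappa+CK\varepsilon(\kappa).
\]
Hence $K^{-1}\int_0^K\|v_t\|_2^2\,dt\to0$, and there are times $t_n$ with $\int_{t_n-n}^{t_n+n}\|v_t\|_2^2\,dt\to0$.

Let $(\tilde u,V,p)$ be a limit of $T_{t_n}(u,v,p)$. Then $V\in L^2(\R^2)$ does not depend on time, and the second equation gives $|\tilde u(t)|^2=V$. Thus $V\ge0$, $\|V\|_1=m_*$, and
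\[
\int V\bigl|e^{-it(H_0+V)}\tilde u(0)\bigr|^2dx=\|V\|_2^2>0\qquad\text{for all }t.
\]
This contradicts Lemma \ref{l.rage}.

\smallskip
\noindent\textbf{Case (B).} After a rotation and a Galilean transformation, we may assume that $b=(-\beta,0)$ with $\beta>0$, and that $\xi(0)=0$. Then
\begin{equation}\label{wake}
v-\beta\partial_1v=|u|^2,\qquad v(t,x)=\frac1\beta\int_0^\infty e^{-z/\beta}|u(t,x_1+z,x_2)|^2dz.
\end{equation}

\emph{Step 1: uniform bounds.} By \eqref{precomp} and \eqref{wake}, the families $T_kv$ and $\partial_1T_kv$ are precompact in $L^2_{[0,1]}$. No limit can have $\partial_1v=0$, since this would give $v=0$ and then $u=0$. So there is $c_1>0$ such that
\begin{equation}\label{push}
-\int_{J_k}\!\int|u|^2\partial_1v\,dx\,dt=\beta\|\partial_1v\|_{L^2_{J_k}}^2\ge c_1\qquad\text{for all }k.
\end{equation}
Let $\nu$ be as in Lemma \ref{l.mor}. For $x_1\in[l,l+1]$, formula \eqref{wake} gives
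\[
\nu(t,x_1)\le C_\beta\sum_{i\ge0}e^{-i/\beta}n_{l+i}(u(t))^2.
\]
By Young's inequality and Lemma \ref{l.Y},
\begin{equation}\label{nu}
\frac32\int_{J_k}\!\int\nu^2dx_1dt\le C_\beta\|u\|_{L^4(J_k;Y)}^4\le C_1\qquad\text{for all }k.
\end{equation}
Finally, by \eqref{precomp}, for $t\in J_k$ more than half of the mass of $\widehat u(t)$ lies in a ball of fixed radius centered at $\xi(k)$. Taking $t=k+1$ shows that consecutive balls intersect. Hence there is $C_0>0$ such that $|\xi(k)|\le C_0k$ for $k\ge0$.

\smallskip
\emph{Step 2: truncation.} Let $\chi$ be a real, even, smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $D_1=-i\partial_1$ and $R$ large, put
\[
P_R=\chi(D_1/R),\qquad w=P_Ru,\qquad e=[P_R,v]u,\qquad K=\lfloor R/(2C_0)\rfloor.
\]
Lemma \ref{l.mor} applies to $w$ on each $J_k$. In what follows $R\to\infty$, and all error terms are uniform in $0\le k\le K$. For these $k$ we have $|\xi_1(k)|\le R/2$. On $J_k$ write $u=u^\flat+u^\sharp$ and $v=v^\flat+v^\sharp$, where
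\[
u^\flat=\chi\bigl(16(D_1-\xi_1(k))/R\bigr)u,\qquad v^\flat=\chi(16D_1/R)v.
\]
By precompactness, $\|u^\sharp\|_{X_{J_k}}+\|\partial_1v^\sharp\|_{L^2_{J_k}}=o(1)$. The $x_1$-frequencies of $u^\flat$ and of $v^\flat u^\flat$ lie in $[-3R/4,3R/4]$, so $P_R$ fixes both functions. Thus
\[
e=[P_R,v^\sharp]u+[P_R,v^\flat]u^\sharp.
\]
Writing $P_R$ as a convolution in $x_1$ gives $\|[P_R,V]f\|_{4/3}\le CR^{-1}\|\partial_1V\|_2\|f\|_4$. We conclude that
\[
\|w-u\|_{X_{J_k}}=o(1),\qquad\|e\|_{L^{4/3}_{J_k}}=o(R^{-1}),\qquad\|\partial_1w\|_{X_{J_k}}=O(R).
\]
In particular $\mathcal E=o(1)$. Fix $\eta>0$. Summing \eqref{P} and \eqref{M} over $0\le k<K$, and using \eqref{push} and \eqref{nu}, we get
\begin{equation}\label{sums}
\cP(K)-\cP(0)\ge c_1K-o(R),\qquad\cM(K)-\cM(0)\le C_1K+o(R).
\end{equation}

\smallskip
\emph{Step 3: comparison of the two momenta.} The part of $u(k)$ whose $x_1$-frequency is farther than $R^{1/2}$ from $\xi_1(k)$ has $L^2$ norm $o(1)$. Hence $\|(D_1-\xi_1(k))w(k)\|_2=o(R)$, and $j=\xi_1(k)\rho+o(R)$ in $L^1(dx_1)$ at time $k$. Moreover
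\[
\int\rho\,dx_1=m_*+o(1),\qquad\int\frac\rho\Theta\,dx_1=\Lambda+o(1),\qquad\Lambda:=\log\Bigl(1+\frac{m_*}\eta\Bigr).
\]
Therefore $\cP(k)=m_*\xi_1(k)+o(R)$ and $\cM(k)=\Lambda\xi_1(k)+o(R)$. Inserting this in \eqref{sums},
\[
\frac{c_1}{m_*}K-o(R)\le\xi_1(K)\le\frac{C_1}\Lambda K+o(R).
\]
Dividing by $K$ and letting $R\to\infty$ gives $\log(1+m_*/\eta)\le m_*C_1/c_1$. The constants $c_1$ and $C_1$ do not depend on $\eta$, so this fails for small $\eta$. \qed

\subsection{Proof of Theorem \ref{t.main}}

By Proposition \ref{p.v}, the solution is global and belongs to $\cS$ on $(0,\infty)$, with $p=(\mu,0)$ and $B=B(M)$. By Proposition \ref{p.rigid}, $\|u\|_{L^4_{[0,\infty)}}^4\le\cZ(M)<\infty$. Together with \eqref{vu}, this proves (i).

Since $uv\in L^{4/3}_{[0,\infty)}$, the function $S(-t)u(t)$ converges in $L^2$. Since $v$ and $\mu v_t=|u|^2-v$ both belong to $L^2_{[0,\infty)}$, we have $\|v(t)\|_2\to0$. This proves (ii). \qed

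\section{\textbf{Higher regularity and the limit of vanishing delay}}

We now show that the bounds of Theorem \ref{t.main} exclude blow-up at infinity.

\begin{theorem}\label{t.reg}
Let $(u,v)$, $u_+$ and $M$ be as in Theorem \ref{t.main}.
\begin{enumerate}
\item[(a)] If $u_0\in H^1$, then $u\in C([0,\infty);H^1)$ and
\[
\sup_{t\ge0}\bigl(\|\nabla u(t)\|_2^2+\|v(t)\|_2^2\bigr)\le C(M)\bigl(\|\nabla u_0\|_2^2+\mu^{-1}\bigr).
\]
Moreover $S(-t)u(t)\to u_+$ in $H^1$, and $E(t)$ increases to $\|\nabla u_+\|_2^2$.
\item[(b)] If $(u_0,v_0)\in H^s\times H^s$ with $s>0$, then
\[
\sup_{t\ge0}\bigl(\|u(t)\|_{H^s}+\mu^{1/2}\|v(t)\|_{H^s}\bigr)\le C(M,s)\bigl(\|u_0\|_{H^s}+\mu^{1/2}\|v_0\|_{H^s}\bigr),
\]
and $(S(-t)u(t),v(t))\to(u_+,0)$ in $H^s\times H^s$.
\item[(c)] If $(u_0,v_0)\in\Sigma\times H^1$, then $S(-t)u(t)\to u_+$ in $\Sigma$, and $\|u(t)\|_p=O(t^{-1+2/p})$ for $2<p<\infty$.
\end{enumerate}
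\end{theorem}

\begin{proof}
(a) By the spectral theorem, as $\kappa\to\infty$ the quantity $Q_\kappa(t)$ of Lemma \ref{l.energy} increases to
\[
Q(t)=\tfrac12\|\nabla u(t)\|_2^2+\int v|u|^2dx,
\]
understood as $+\infty$ if $u(t)\notin H^1$. By \eqref{ukappa}, $u_\kappa\to u$ in $L^4_{[0,\infty)}$. So \eqref{Q} gives
\[
Q(t)=Q(0)+\int_0^t\!\!\int v_t|u|^2dx\,dt'\le Q(0)+C(M)/\mu.
\]
By the Gagliardo-Nirenberg inequality, $|\int v|u|^2|\le\frac14\|\nabla u\|_2^2+C(M)/\mu$, and the stated bound follows. Then $u$ is continuous in $L^4$ and weakly continuous in $H^1$. Since $Q$ is continuous, $u$ is continuous in $H^1$. As $E=2Q-\|v\|_2^2$, we also obtain \eqref{energy}.

Next, \eqref{ukappa} and \eqref{Q} give $|Q_\kappa(t')-Q_\kappa(t)|\le\varepsilon(t)$ for $t'>t$, where
\[
\varepsilon(t)=4\|v_t\|_{L^2_{[t,\infty)}}\|u\|_{L^4_{[t,\infty)}}^2\to0\qquad(t\to\infty).
\]
By Theorem \ref{t.main}(ii), $Q_\kappa(t')\to\lan\kappa H_0(H_0+\kappa)^{-1}u_+,u_+\ran$ as $t'\to\infty$. Letting then $\kappa\to\infty$, we find $|\frac12\|\nabla u_+\|_2^2-Q(t)|\le\varepsilon(t)$. Since $\int v|u|^2\to0$, this shows that $\|\nabla u(t)\|_2\to\|\nabla u_+\|_2$. Hence $S(-t)u(t)\to u_+$ strongly in $H^1$, and $E(t)\to\|\nabla u_+\|_2^2$.

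\smallskip
(b) Put $\mathcal D=(1-\Delta)^{s/2}$. By the fractional Leibniz rule, the local contraction argument propagates $H^s\times H^s$ regularity on the interval of $L^2\times L^2$ existence. So the norms below are finite on bounded intervals.

Let $\delta=\delta(s)$ be small. By Theorem \ref{t.main}, $[0,\infty)$ splits into at most $C(M,s)$ intervals $J$ on which $\|u\|_{L^4_J}+\|v\|_{L^2_J}\le\delta$. Let $t_0$ be the left endpoint of $J$, and put
\[
U=\|\mathcal Du\|_{X_J},\qquad W=\|\mathcal Dv\|_{L^2_J}+\mu^{1/2}\sup_J\|\mathcal Dv(t)\|_2.
\]
The Strichartz estimates, the Leibniz rule and Young's inequality in \eqref{v} give
\begin{equation}\label{UW}
U\le C\|u(t_0)\|_{H^s}+C\delta(U+W),\qquad W\le C\mu^{1/2}\|v(t_0)\|_{H^s}+C\delta U.
\end{equation}
We absorb the terms with $\delta$, first on bounded subintervals, and iterate. This proves the bound. It also shows that $\mathcal D(uv)\in L^{4/3}_{[0,\infty)}$ and $\mathcal Dv,\mathcal Dv_t\in L^2_{[0,\infty)}$, which gives the convergence.

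\smallskip
(c) As in \cite{CO}, we use $\Gamma=x+it\nabla=S(t)xS(-t)$. With $Z=t\nabla v$,
\[
(i\partial_t+\tfrac12\Delta)\Gamma u=v\,\Gamma u+iuZ,\qquad\mu Z_t+Z=2\im(\overline u\,\Gamma u)+\mu\nabla v,\qquad Z(0)=0.
\]
By (b), $\nabla v\in L^2_{[0,\infty)}$, so the first equation gives $\Gamma u\in X_J$ for bounded $J$. The pair $(\Gamma u,Z)$ satisfies the estimates \eqref{UW} in place of $(\mathcal Du,\mathcal Dv)$, with the additional term $C\mu\|\nabla v\|_{L^2_J}$ in the second one. Thus $\Gamma u\in X_{[0,\infty)}$ and $Z\in L^2_{[0,\infty)}$, and $xS(-t)u(t)$ converges in $L^2$. The decay follows from
\[
\|u\|_p\le C_p\,t^{-1+2/p}\|u\|_2^{2/p}\|\Gamma u\|_2^{1-2/p}.\qedhere
\]
\end{proof}

Because the bounds do not depend on $\mu$, the singular limit is valid for all times. No compatibility between $v_0$ and $|u_0|^2$ is needed.

\begin{theorem}\label{t.limit}
Let $N=2$, $\lambda=1$ and $\mu_n\to0$. Let $(u_n,v_n)$ solve \eqref{SD} with $\mu=\mu_n$, where $u_n(0)\to u_0$ in $L^2$ and $\sup_n\mu_n\|v_n(0)\|_2^2<\infty$. Let $u$ be the solution of \eqref{NLS} with $u(0)=u_0$. Then
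\[
\sup_{t\ge0}\|u_n(t)-u(t)\|_2+\|u_n-u\|_{L^4_{[0,\infty)}}+\bigl\|v_n-e^{-t/\mu_n}v_n(0)-|u|^2\bigr\|_{L^2_{[0,\infty)}}\to0.
\]
In particular, the scattering states of $u_n$ converge in $L^2$ to that of $u$.
\end{theorem}

\begin{proof}
Extend $v_n$ by zero to $t<0$. By Theorem \ref{t.main}, every subsequence has a further subsequence along which $v_n\wto V$ in $L^2_\R$. By Lemma \ref{l.weak}, $u_n\to\tilde u=\cU(V,0,u_0)$ in $X_{[0,\infty)}$. Passing to the limit in $\mu_n\partial_tv_n+v_n=|u_n|^2$ gives $V=|\tilde u|^2$ for $t>0$. By uniqueness for \eqref{NLS}, $\tilde u=u$, so the whole sequence converges. The statement about $v_n$ follows from \eqref{v}, whose kernel is an approximate identity in time.
\end{proof}

\section{\textbf{Concluding Remarks}}

\subsection{On the sign and the dimension}
Theorem \ref{t.main} is false for $\lambda=-1$, because each standing wave $e^{it}\varphi(x)$ of \eqref{NLS} gives the solution $(e^{it}\varphi,-|\varphi|^2)$ of \eqref{SD}. The proof of Proposition \ref{p.v} uses the scale invariance of the $L^1$ norm of a potential, which is special to $N=2$. We make no claim about large data for $N=3$. The function $C(M)$ is obtained by compactness and is not explicit.

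\subsection{A spatially delayed response}
For $a=0$ condition \eqref{aB} is void. Proposition \ref{p.rigid} therefore also bounds the $L^4$ norm of every $L^2$ solution of
\[
iu_t+\tfrac12\Delta u=u\,(1+b\cdot\nabla)^{-1}|u|^2,\qquad x\in\R^2,
\]
in terms of its mass alone, uniformly in $b\in\R^2$.

\subsection{Comparison with the cubic NLS}
The table compares the two defocusing models for $N=2$.

\medskip
\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
 & \textbf{Cubic NLS} & \textbf{Schr\"odinger-Debye}\\
\hline\hline
Energy & conserved & increasing and bounded (Theorem \ref{t.reg})\\
\hline
Scattering & all data in $L^2$ (\cite{Dodson}) & all data in $L^2\times L^2$ (Theorem \ref{t.main})\\
\hline
$L^4$ bound depends on & $\|u_0\|_2^2$ & $\|u_0\|_2^2+\mu\|v_0\|_2^2$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{BB} C. Besse and B. Bid\'egaray, \emph{Numerical study of self-focusing solutions to the Schr\"odinger-Debye system}, M2AN Math. Model. Numer. Anal. \textbf{35} (2001), 35--55.

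\bibitem{Bidegaray} B. Bid\'egaray, \emph{The Cauchy problem for Schr\"odinger-Debye equations}, Math. Models Methods Appl. Sci. \textbf{10} (2000), 307--315.

\bibitem{CG} X. Carvajal and P. Gamboa, \emph{Global well-posedness for the critical Schr\"odinger-Debye system}, Dyn. Partial Differ. Equ. \textbf{11} (2014), 251--268.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products and correlation estimates with applications to nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{62} (2009), 920--968.

\bibitem{CC} A. J. Corcho and J. C. Cordero, \emph{Asymptotic behavior of the Schr\"odinger-Debye system with refractive index of square wave amplitude}, arXiv:1705.01003.

\bibitem{CL} A. J. Corcho and F. Linares, \emph{Well-posedness for the Schr\"odinger-Debye equation}, Contemp. Math. \textbf{362} (2004), 113--131.

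\bibitem{CM} A. J. Corcho and C. Matheus, \emph{Sharp bilinear estimates and well-posedness for the 1-D Schr\"odinger-Debye system}, Differential Integral Equations \textbf{22} (2009), 357--391.

\bibitem{COS} A. J. Corcho, F. Oliveira and J. D. Silva, \emph{Local and global well-posedness for the critical Schr\"odinger-Debye system}, Proc. Amer. Math. Soc. \textbf{141} (2013); arXiv:1102.2874.

\bibitem{CS} A. J. Corcho and J. D. Silva, \emph{On the unboundedness of higher regularity Sobolev norms of solutions for the critical Schr\"odinger-Debye system with vanishing relaxation delay}, arXiv:1510.02434.

\bibitem{CO} S. Correia and F. Oliveira, \emph{Scattering theory for the Schr\"odinger-Debye system}, Nonlinearity \textbf{31} (2018); arXiv:1709.03847.

\bibitem{Dodson} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. \textbf{165} (2016), 3435--3516.

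\bibitem{FP} G. Fibich and G. Papanicolaou, \emph{Self-focusing in the perturbed and unperturbed nonlinear Schr\"odinger equation in critical dimension}, SIAM J. Appl. Math. \textbf{60} (1999), 183--240.

\bibitem{GB} L. Gagnon and P.-A. B\'elanger, \emph{Soliton self-frequency shift versus Galilean-like symmetry}, Opt. Lett. \textbf{15} (1990), 466--468.

\bibitem{KM} C. E. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. \textbf{166} (2006), 645--675.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. \textbf{40} (1991), 33--69.

\bibitem{Keraani} S. Keraani, \emph{On the blow up phenomenon of the critical nonlinear Schr\"odinger equation}, J. Funct. Anal. \textbf{235} (2006), 171--192.

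\bibitem{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.

\bibitem{KV} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. \textbf{17} (2013), 325--437.

\bibitem{KT} H. Koch and D. Tataru, \emph{Carleman estimates and absence of embedded eigenvalues}, Comm. Math. Phys. \textbf{267} (2006), 419--449.

\bibitem{MV} F. Merle and L. Vega, \emph{Compactness at blow-up time for $L^2$ solutions of the critical nonlinear Schr\"odinger equation in 2D}, Internat. Math. Res. Notices (1998), no. 8, 399--425.

\bibitem{Newell} A. C. Newell and J. V. Moloney, \emph{Nonlinear Optics}, Addison-Wesley, 1992.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

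\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.

\end{thebibliography}

\end{document}
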